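\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Smooth Interfaces for Fractional Pressure]{A Boundary Harnack Principle and Smooth Interfaces for the Porous Medium Equation with Fractional Pressure on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

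\begin{abstract}
We prove that the interfaces of the one-dimensional porous medium equation with fractional pressure $p=(-\Delta)^{-s}u$ are $C^\infty$, for every $0<s<1$. This holds for all positive times if the initial density is nondegenerate on an interval, and after a finite time for every compactly supported initial measure. The density is then the power $1-s$ of the distance to the interfaces, multiplied by a positive function that is smooth up to them.

The main tool is a boundary Harnack principle for the quotient of the Barenblatt profile and the solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the free boundary in the porous medium equation with fractional pressure,
\begin{equation}\label{eq:pme}
\partial_tu=\operatorname{div}(u\nabla p),\qquad p=(-\Delta)^{-s}u,\qquad u\geq0,\quad 0<s<1,
\end{equation}
introduced by Caffarelli and V\'azquez \cite{CV1}. In one dimension it also models the motion of dislocations \cite{BKM}. Solutions propagate with finite speed, so their support has a free boundary. This free boundary is thin: in the extension of \cite{CS}, the pressure solves a local equation outside the lower-dimensional set $\operatorname{supp}u$, whose edge has codimension two.

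The regularity of this free boundary, and the optimal regularity of $u$ near it, have remained open; see \cite{Va} for a survey of the theory. We answer both questions in one space dimension, for every $s\in(0,1)$. Write $\xi$ for the space variable. We show that
\begin{equation}\label{eq:main}
\begin{gathered}
u(\xi,t)=\big[(r_+(t)-\xi)(\xi-r_-(t))\big]_+^{1-s}\,h(\xi,t),\\
r_\pm\in C^\infty,\qquad h>0,\qquad h\in C^\infty(\{r_-(t)\leq\xi\leq r_+(t)\}),
\end{gathered}
\end{equation}
in each of the following situations.
\begin{itemize}
\item[(A)] For all $t>0$, if $u_0$ is supported on an interval and is nondegenerate there (Theorem~\ref{thm:nondeg}). For example, $u_0$ may be comparable to any power $\beta\in(-1,1-s]$ of the distance to the endpoints. No continuity of $u_0$ is needed.
\item[(B)] For all $t>C_s\,\ell^{3-2s}/M$, if $u_0$ is an arbitrary nonnegative measure of mass $M$ supported in an interval of length $\ell$ (Theorem~\ref{thm:eventual}).
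\end{itemize}
Some waiting time is necessary in (B), since the support may begin with several components. We do not describe the free boundary before that time for degenerate data. We also do not treat higher dimensions, where the comparison principle used below is not available.

We now recall what is known for local and for fractional pressure.

\subsection*{Local pressure}
For $s=0$, \eqref{eq:pme} is the classical porous medium equation. In one dimension its interfaces are $C^1$ once they have started to move \cite{CF}, and in fact smooth \cite{AV,HK} and analytic \cite{An}. In higher dimensions, compactly supported solutions have a smooth free boundary for large times \cite{KKV}. These results rest on the local structure of the equation.

\subsection*{Fractional pressure}
Existence and finite propagation were proved in \cite{CV1}, and the H\"older continuity of $u$ in \cite{CSV,CV3}. Self-similar Barenblatt solutions were found in \cite{BKM,CV2,BIK}. In one dimension the Cauchy problem is well posed, either as a viscosity problem for the primitive of $u$ \cite{BKM} or as the gradient flow of a convex energy \cite{CFP,CHSV,LMS}. We use the second formulation. Convergence to the Barenblatt profile is studied in \cite{CV2,CHSV}. Periodic solutions that stay away from zero, and so have no free boundary, are smooth; see \cite{DKRT,ST}.

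The closest result on the free boundary concerns $s=1/2$ on the line. There the equation reduces to the complex Burgers equation, and Biane \cite{Bi} analysed the support and its edges by explicit formulas. For $s\neq1/2$ we know of no earlier proof, beyond the explicit solutions, that the interface is $C^1$ or that $u$ has the Barenblatt exponent there.

\subsection*{The boundary Harnack approach}
Our argument parallels the scheme that Petrosyan and Shi \cite{PS}, building on \cite{AC}, developed for thin parabolic free boundaries. One forms a quotient of two derivatives that vanish at the free boundary, and starts from a nondegeneracy bound. The oscillation of the quotient is then shown to decay from scale to scale, up to the edge of the slit. Regularity of the free boundary follows.

Here the two functions are the derivatives of the mass functions of the Barenblatt solution and of $u$, taken at points of equal mass. The theorems of \cite{PS} concern the heat equation and do not apply to them, so we prove the boundary Harnack principle directly. It comes from a comparison principle for the quotient. For a system of repelling particles, this comparison is the elementary fact that the gaps between neighbours form a cooperative system.

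Several ideas are borrowed. The barrier in the oscillation lemma is modelled on Silvestre's \cite{Si}. The projection onto monotone maps is used as in \cite{NS}. The gain of time regularity is a finite-difference form of Bony's paralinearization \cite{Bo}. The proof of (B) combines De Giorgi's iteration with a two-point maximum principle, as in \cite{KNV}. For $s=1/2$, nonlocal H\"older theory was applied to the linearized particle flow by Erd\H os and Yau \cite{EY}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes the notation and rewrites the equation in Lagrangian form.

Section~\ref{sec:comparison} proves the comparison principle, which gives two-sided bounds on the quotient.

Section~\ref{sec:bhp} proves the boundary Harnack principle.

Section~\ref{sec:higher} improves H\"older continuity to smoothness, first in time and then in space.

Section~\ref{sec:fb} applies these results to the free boundary and proves (A) and (B).

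\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
\begin{align*}
&a=2-2s\in(0,2)&&\text{the order of the equation}\\
&f(z)=|z|^{-a}\sgn z&&\text{the force kernel}\\
&I=[-1,1]&&\text{the interval of labels $x,y$}\\
&w=\kappa(1-x^2)_+^{a/2},\quad d\mu=w\,dx&&\text{the Barenblatt profile}\\
&H=L^2(I,\mu),\quad\langle\cdot,\cdot\rangle,\quad\|\cdot\|&&\text{the basic Hilbert space}\\
&\cX&&\text{increasing bi-Lipschitz maps $I\to\R$}\\
&\cD\phi(x,y)=\frac{\phi(x)-\phi(y)}{x-y}&&\text{the difference quotient}\\
&\lambda(t)=((1+a)t)^{1/(1+a)}&&\text{the solution of $\dot\lambda=\lambda^{-a}$, $\lambda(0)=0$}
\end{align*}
For functions on $I$, a prime denotes the derivative in $x$. A dot denotes the derivative in $t$.

We regard $f$ as a principal value distribution. By the Fourier transform there is $c_a>0$ such that
\begin{equation}\label{eq:fourier}
f*u=-c_a\,p_\xi,\qquad (f*u)_\xi=c_a(-\Delta)^{a/2}u.
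\end{equation}
For $s\geq1/2$, the first identity is the definition of $p_\xi$. After multiplying time by a constant, \eqref{eq:pme} on the line becomes
\begin{equation}\label{eq:euler}
u_t+(uv)_\xi=0,\qquad v=f*u.
\end{equation}
By \cite{Ge}, $(-\Delta)^{a/2}w$ is a positive constant in $(-1,1)$. Since $f*w$ is odd and continuous, we can fix $\kappa>0$ so that
\begin{equation}\label{eq:getoor}
(f*w)(x)=x,\qquad x\in I.
\end{equation}
If $u$ solves \eqref{eq:euler}, so does $cu(\xi,ct)$. We therefore assume that the mass of $u$ is $\mu(I)$.

\subsection{Lagrangian formulation}
Let $W(z)=z^{1-a}/(a-1)$ for $z>0$, or $W(z)=-\log z$ if $a=1$. Put $W(0)=W(0+)$, and $W=+\infty$ on $(-\infty,0)$. Then $W$ is convex and nonincreasing, and
\[
E(X)=\iint_{y<x}W\big(X(x)-X(y)\big)\,d\mu(x)\,d\mu(y)
\]
is convex and lower semicontinuous on $H$. The closure of its domain is the cone of nondecreasing maps. By \cite{Br}, the equation $-X_t\in\partial E(X)$ generates a contraction semigroup on this cone.

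Given a compactly supported measure $u_0$, let $X_0$ be the nondecreasing map that pushes $\mu$ forward to $u_0$, and let $X(t)$ be the flow starting at $X_0$. The \emph{solution} $u(t)$ is the push-forward of $\mu$ by $X(t)$. This is the Wasserstein gradient flow, written in one dimension. We also call $X$ a solution. If $X$ is a solution, so are $-X(-x,t)$ and $\rho^{-1}X(x,\rho^{1+a}t)$ for $\rho>0$.

When $X(t)\in\cX$, the support of $u(t)$ has the endpoints $r_\pm(t)=X(\pm1,t)$, and
\begin{equation}\label{eq:G}
G(x,t):=X'(x,t)=\frac{w(x)}{u(X(x,t),t)}.
\end{equation}
This is the quotient mentioned in the introduction.

For $X\in\cX$ and Lipschitz $\phi$, the derivative of $E$ at $X$ in the direction $\phi$ is $-\cN(X;\phi)$, where
\[
\cN(X;\phi)=\frac12\iint f\big(X(x)-X(y)\big)\big(\phi(x)-\phi(y)\big)\,d\mu(x)\,d\mu(y).
\]
The integrand is $O(|x-y|^{1-a})$, so the integral converges absolutely. By \eqref{eq:getoor}, $\cN(bx;\phi)=b^{-a}\langle x,\phi\rangle$ for $b>0$. Hence the maps $Z=\lambda(t+\theta)x$ satisfy $\langle Z_t,\phi\rangle=\cN(Z;\phi)$. They are the Barenblatt solutions.

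\subsection{The velocity of a smooth map}

\begin{lemma}\label{lem:velocity}
Let $Z\in\cX$ be smooth in a neighbourhood, relative to $I$, of a closed interval $J\subset I$. Then
\[
N[Z](x)=\pv\int f\big(Z(x)-Z(y)\big)\,d\mu(y)
\]
is continuous on $J$, and $\cN(Z;\phi)=\langle N[Z],\phi\rangle$ for Lipschitz $\phi$ vanishing outside $J$. Moreover, for $x\in J\cap(-1,1)$ and $g=Z'(x)$,
\begin{equation}\label{eq:Nprime}
N[Z]'(x)=g^{-a}+ag\,\pv\int\frac{g^{-1-a}-\cD Z(x,y)^{-1-a}}{|x-y|^{1+a}}\,d\mu(y).
\end{equation}
\end{lemma}

\begin{proof}
Let $N_\epsilon$ be the integral over $|x-y|>\epsilon$. We have $f(Z(x)-Z(y))=g^{-a}f(x-y)+O(|x-y|^{1-a})$, and $w\in C^{a/2}(\R)$ with $a/2>a-1$. So $N_\epsilon$ converges uniformly on $J$. This gives the first two claims, the second by symmetrization.

Locally uniformly in $J\cap(-1,1)$,
\[
N_\epsilon'(x)=-ag\int_{|x-y|>\epsilon}\frac{\cD Z(x,y)^{-1-a}}{|x-y|^{1+a}}\,d\mu(y)+\frac{w(x-\epsilon)+w(x+\epsilon)}{g^a\epsilon^a}+O(\epsilon^{2-a}),
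\]
because the terms of order $\epsilon^{1-a}$ at $y=x\pm\epsilon$ cancel. For the identity map this expression tends to $1$, by \eqref{eq:getoor}. Subtracting $g^{-a}$ times the expression for the identity gives \eqref{eq:Nprime}.
\end{proof}

\section{Comparison of Slopes}\label{sec:comparison}

In this section we show that inequalities between $X'$ and the slope of a Barenblatt solution persist in time. Let $\Pi$ be the projection of $H$ onto the cone of nonincreasing functions, and put
\[
\psi[Y]=Y-\Pi Y.
\]
Thus $\psi[Y]=0$ exactly when $Y$ is nonincreasing. The function $\frac12\|\psi[Y]\|^2$ is half the squared distance to a closed convex set. Hence for $Y\in W^{1,2}(t_1,t_2;H)$,
\begin{equation}\label{eq:dist}
\frac{d}{dt}\,\frac12\|\psi[Y]\|^2=\langle Y_t,\psi[Y]\rangle.
\end{equation}

\begin{lemma}\label{lem:pools}
Let $Y$ be Lipschitz and $\psi=\psi[Y]$. Then $\psi$ is Lipschitz, and there is a countable family of disjoint open intervals $P\subset(-1,1)$, called pools, such that:
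\begin{itemize}
\item[(i)] $\Pi Y$ is constant on each pool, and $\psi=0$ on the rest of $(-1,1)$;
\item[(ii)] $\int_P\phi\,\psi\,d\mu\leq0$ for every bounded nonincreasing $\phi$ on a pool $P$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the mass $\mu([-1,x])$ as the variable. If $\Phi$ is the primitive of $Y$ and $\widehat\Phi$ is its least concave majorant, then $\Pi Y$ is the derivative of $\widehat\Phi$; see \cite{NS}. The pools are the components of $\{\Phi<\widehat\Phi\}$, and $\widehat\Phi$ is affine on each of them.

At an interior point of $\{\Phi=\widehat\Phi\}$, the concave function $\widehat\Phi$ is touched from below by the $C^1$ function $\Phi$. So $\Pi Y=Y$ there. This proves (i), and shows that the Lipschitz constant of $\Pi Y$ in $x$ is at most that of $Y$. Finally, $\Phi-\widehat\Phi$ is negative in $P$ and vanishes at its ends, so (ii) follows on integrating by parts.
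\end{proof}

\begin{lemma}[Monotonicity]\label{lem:key}
Let $X,Z\in\cX$ and $\psi=\psi[X-Z]$. Then almost everywhere, each of $(X-\psi)'$ and $(Z+\psi)'$ equals $X'$ or $Z'$, and
\[
\cN(X;\psi)\leq\cN(Z;\psi).
\]
\end{lemma}

\begin{proof}
Let $Y=X-Z$. We have $\psi'=Y'$ on the pools and $\psi'=0$ a.e.\ elsewhere. This gives the first claim. In particular $V=X-\psi=Z+\Pi Y$ belongs to $\cX$. Since $f$ decreases on $(0,\infty)$, we have $\cN(X;\psi)\leq\cN(V;\psi)$. It remains to prove $\cN(V;\psi)\leq\cN(Z;\psi)$.

The finite partial sums of $\psi=\sum_P\psi\chi_P$ are uniformly Lipschitz. By dominated convergence, it is enough to treat $\psi\chi_P$ for one pool $P$. Since $V-Z$ is constant on $P$,
\[
\cN(V;\psi\chi_P)-\cN(Z;\psi\chi_P)=\int_{I\setminus P}\int_P\phi_y(x)\,\psi(x)\,d\mu(x)\,d\mu(y),
\]
where $\phi_y(x)=f(V(x)-V(y))-f(Z(x)-Z(y))$.

Fix $y\notin\overline P$ and put $A=|Z(x)-Z(y)|$. Because $\Pi Y$ is nonincreasing, $|V(x)-V(y)|=A-e$ with $e\geq0$ independent of $x\in P$. The function $(A-e)^{-a}-A^{-a}$ is nonincreasing in $A$. If $y$ lies to the left of $P$, then $\phi_y$ equals this function and $A$ increases with $x$. If $y$ lies to the right, then $\phi_y$ equals its negative and $A$ decreases with $x$. In both cases $\phi_y$ is nonincreasing on $P$, and Lemma~\ref{lem:pools}(ii) applies.
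\end{proof}

\begin{proposition}\label{prop:comparison}
Let $X$ be the solution starting at $X_0$.
\begin{itemize}
\item[(i)] Suppose that $X_0\in\cX$ and $\lambda(\theta_1)\leq X_0'\leq\lambda(\theta_2)$, with $\theta_1>0$. Then
\begin{equation}\label{eq:twosided}
\lambda(t+\theta_1)\leq X'(\cdot,t)\leq\lambda(t+\theta_2),\qquad t\geq0.
\end{equation}
Moreover $X\in W^{1,2}(0,T;H)$ for all $T$, and for a.e.\ $t$
\begin{equation}\label{eq:weak}
\langle X_t,\phi\rangle=\cN(X;\phi)\quad\text{for every Lipschitz }\phi.
\end{equation}
\item[(ii)] For any $X_0$, the function $X(x,t)-\lambda(t)x$ is nondecreasing in $x$. If $X_0$ is Lipschitz with $X_0'\leq\lambda(\theta)$ and $\theta>0$, then $X(t)$ is Lipschitz with $X'\leq\lambda(t+\theta)$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (ii) follows from (i), by approximating $X_0$ in $H$ by elements of $\cX$ and using the contraction property.

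To prove (i), fix $T$ and choose $\Lambda$ with $\Lambda^{-1}<\lambda(\theta_1)$ and $\Lambda>\lambda(T+\theta_2)$. Let $\cK=\{V\in\cX:\Lambda^{-1}\leq V'\leq\Lambda\}$, a closed convex subset of $H$. For the moment, let $X$ denote the gradient flow of $E$ restricted to $\cK$. It belongs to $W^{1,2}(0,T;H)$, and for a.e.\ $t$
\begin{equation}\label{eq:vi}
\langle X_t,V-X\rangle\geq\cN(X;V-X)\quad\text{for all }V\in\cK.
\end{equation}

Take $Z=\lambda(t+\theta_2)x$ and $\psi=\psi[X-Z]$. By Lemma~\ref{lem:key}, $X-\psi\in\cK$ and
\[
\langle X_t,\psi\rangle\leq\cN(X;\psi)\leq\cN(Z;\psi)=\langle Z_t,\psi\rangle.
\]
By \eqref{eq:dist}, $\psi$ remains zero. This is the upper bound in \eqref{eq:twosided}. The lower bound follows in the same way from $Z=\lambda(t+\theta_1)x$, $\psi=\psi[Z-X]$ and $V=X+\psi$. The constraint is therefore not active, and \eqref{eq:vi} gives \eqref{eq:weak}.

It remains to identify $X$ with the unconstrained flow. By \eqref{eq:weak} and convexity,
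\begin{equation}\label{eq:subgrad}
E(V)\geq E(X)-\langle X_t,V-X\rangle
\end{equation}
for all $V\in\cX$. Now let $E(V)<\infty$ and $\epsilon>0$. Choose $V_n\in\cX$ with $V_n'\geq\epsilon$ and $V_n\to V+\epsilon x$ in $H$ and a.e. The integrands of $E(V_n)$ are bounded above by the integrable function $W(\epsilon(x-y))$. Hence $\limsup E(V_n)\leq E(V+\epsilon x)\leq E(V)$. Letting $\epsilon\to0$, we obtain \eqref{eq:subgrad} for $V$. Thus $-X_t\in\partial E(X)$.
\end{proof}

We say that $X$ is a \emph{bi-Lipschitz solution} on $[t_1,t_2]$ if $X(t_1)\in\cX$. Then \eqref{eq:weak} holds there, and $\Lambda^{-1}\leq G\leq\Lambda$ for some $\Lambda\geq2$.

\section{Boundary Harnack Principle}\label{sec:bhp}

We now show that the quotient \eqref{eq:G}, once bounded above and below, is H\"older continuous up to the free boundary. Constants in this section depend only on $a$ and $\Lambda$, unless stated otherwise.

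\begin{theorem}[Boundary Harnack principle]\label{thm:bhp}
Let $X$ be a bi-Lipschitz solution on $[t_1,t_2]$ with $\Lambda^{-1}\leq G\leq\Lambda$. There is $\alpha=\alpha(a,\Lambda)\in(0,1)$ such that, for every $\eta>0$,
\[
\|G\|_{C^\alpha(I\times[t_1+\eta,t_2])}\leq C(a,\Lambda,\eta).
\]
\end{theorem}

Fix a point $(x_0,t_0)$. By reflection we may assume $x_0\in[-1,0]$. For $0<r\leq1/10$ put
\[
I_r=I\cap[x_0-r,x_0+r],\qquad w_r=(1+x_0+r)^{a/2},\qquad \tau_r=r^a/w_r.
\]
Here $\tau_r$ is the natural time scale at distance $r$ from $x_0$. We have $cr^2\leq\tau_r\leq r^{a/2}$, and $\tau_{\theta r}\leq\theta^{a/2}\tau_r$ for $\theta\leq1$. The formula for $w$ gives
\begin{equation}\label{eq:weight}
\begin{aligned}
&w(y)\leq Cw_r\big(1+|y-x_0|/r\big)^{a/2}&&\text{for all }y,\\
&w\geq cw_r,\quad |w'|\leq Cw_r/r&&\text{on }[x_0+3r,x_0+5r],\\
&|w(x)-w(y)|\leq Cw_r\big(|x-y|/r\big)^{a/2}&&\text{for }x,y\in[x_0-3r,x_0+3r].
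\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:tail}
\int_{I\setminus I_r}|y-x_0|^{-1-a}\,d\mu(y)\leq C/\tau_r.
\end{equation}

The proof of the theorem needs two lemmas. In both, $0<\epsilon\leq1$, $t_*=t_0-\epsilon\tau_r\geq t_1$, and we assume that
\begin{equation}\label{eq:hyp}
\begin{gathered}
|G(y,t)-b|\leq\delta\,(1+e(y))\quad\text{for all }t\in[t_*,t_0]\text{ and a.e. }y,\\
[b-\delta,b+\delta]\subset[\Lambda^{-1},\Lambda],\qquad \tau_r\leq\epsilon\delta,\qquad \tau_r\int\frac{e(y)\,d\mu(y)}{|y-x_0|^{1+a}}\leq\epsilon.
\end{gathered}
\end{equation}
Here $e\geq0$ is a nondecreasing function of $|y-x_0|$ that vanishes on $I_{5r}$.

The first lemma deals with the time lag. It shows that an average of $G$ changes little in time $\epsilon\tau_r$. Fix a smooth $\rho\geq0$ supported in $B=[x_0+3r,x_0+4r]$, with $\int\rho\,dx=1$ and $|\rho^{(k)}|\leq Cr^{-1-k}$ for $k\leq2$.

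\begin{lemma}\label{lem:average}
Under \eqref{eq:hyp}, the average $A(t)=\int G(x,t)\rho(x)\,dx$ satisfies $|\dot A|\leq C\delta/\tau_r$ a.e.\ on $[t_*,t_0]$.
\end{lemma}

\begin{proof}
We have $A=\langle X,\zeta\rangle$, where $\zeta=-\rho'/w$ satisfies $|\zeta'|\leq C/(r^3w_r)$. So $\dot A=\cN(X;\zeta)$. Also $\cN(bx;\zeta)=b^{-a}\leq C\delta/\tau_r$. We estimate $\cN(X;\zeta)-\cN(bx;\zeta)$.

For $x,y\in I_{5r}$ we have $|f(X(x)-X(y))-f(b(x-y))|\leq C\delta|x-y|^{-a}$. These pairs contribute at most $C\delta\,(r^3w_r)^{-1}w_r^2r^{3-a}=C\delta/\tau_r$.

In the remaining pairs that contribute, one point $x$ lies in $B$ and the other point $y$ lies outside $I_{5r}$. For fixed $y$, integration by parts gives
\begin{multline*}
\int_B\big[f(X(x)-X(y))-f(b(x-y))\big]\zeta(x)\,d\mu(x)\\
=a\int_B\frac{b^{-a}-G(x)\,\cD X(x,y)^{-1-a}}{|x-y|^{1+a}}\,\rho(x)\,dx.
\end{multline*}
This is at most $C\delta(1+e(y))|y-x_0|^{-1-a}$ in absolute value. We conclude by \eqref{eq:tail} and \eqref{eq:hyp}.
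\end{proof}

\begin{lemma}[Decay of oscillation]\label{lem:osc}
There is $\epsilon=\epsilon(a,\Lambda)>0$ such that, under \eqref{eq:hyp}, one of the inequalities
\[
G\leq b+\delta-\tfrac12\epsilon^2\delta,\qquad G\geq b-\delta+\tfrac12\epsilon^2\delta
\]
holds a.e.\ on $I_{r/2}$ for all $t\in[t_0-\frac12\epsilon\tau_r,t_0]$.
\end{lemma}

\begin{proof}
The constants $c,C$ below do not depend on $\epsilon$. Suppose first that $A(t_*)\leq b$. For small $\epsilon$, Lemma~\ref{lem:average} gives $A\leq b+\delta/2$ on $[t_*,t_0]$. Since $G\leq b+\delta$ on $B$ and $\rho\leq C/r$, it follows that
\begin{equation}\label{eq:deficit}
\int_B(b+\delta-G)\,dx\geq c\delta r,\qquad t\in[t_*,t_0].
\end{equation}

\step{Step 1: The barrier.}
Fix an even $\phi\in C_c^\infty(\R)$ such that $\phi\leq1$, $\phi=1$ on $[-\frac12,\frac12]$, $\phi\leq0$ outside $[-1,1]$, and $\int_1^2\phi\leq-2$. Put
\[
\phi_r(x)=\phi\big((x-x_0)/r\big),\qquad m(t)=\epsilon\delta\,(t-t_*)/\tau_r\in[0,\epsilon\delta].
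\]
Define $Z(\cdot,t)$ by $Z(x_0,t)=0$ and
\[
Z'=b+\delta-m\phi_r\quad\text{on }I_{3r},\qquad Z'=G\quad\text{on }I\setminus I_{3r}.
\]
For small $\epsilon$ we have $1/(2\Lambda)\leq Z'\leq2\Lambda$.

Let $Y=X-Z$ and $\psi=\psi[Y]$. Then $Y'\leq m\phi_r$ on $I_{3r}$, and $Y'=0$ elsewhere. So $Y$ is nonincreasing on each side of $I_{2r}$. The integrals $\int_{-2}^z\phi$ and $\int_z^2\phi$ are nonpositive for $|z|\leq2$. Hence on $I_{2r}$ we have $Y\geq Y(x_0+2r)$, and also $Y\leq Y(x_0-2r)$ if $x_0-2r>-1$.

The projection of $Y|_{I_{2r}}$ onto the nonincreasing functions on $I_{2r}$ obeys the same constant bounds. Extended by $Y$ outside $I_{2r}$, it is therefore nonincreasing on $I$, and equals $\Pi Y$. Thus $\psi$ vanishes outside $I_{2r}$, and \eqref{eq:dist} may be applied on $I_{2r}$, where $Z$ is smooth. By \eqref{eq:weak} and Lemmas~\ref{lem:key} and~\ref{lem:velocity},
\begin{equation}\label{eq:barrier}
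\frac{d}{dt}\,\frac12\|\psi\|^2=\cN(X;\psi)-\langle Z_t,\psi\rangle\leq\langle N[Z]-Z_t,\psi\rangle.
\end{equation}

\step{Step 2: $N[Z]-Z_t$ is nonincreasing on $I_{2r}$.}
Let $x\in I_{2r}\cap(-1,1)$ and $g=Z'(x)$. We estimate the integral in \eqref{eq:Nprime}. Its numerator is
\[
n(y)=g^{-1-a}-\cD Z(x,y)^{-1-a}.
\]

For $y\in I_{3r}$, Taylor's formula gives
\[
n(y)=\gamma\,m\,\frac{y-x}{r}+O\Big(m\,\frac{|y-x|^2}{r^2}\Big),
\]
with $|\gamma|\leq C$ independent of $y$. On $[x-r,x+r]$ we subtract $w(x)$ from $w(y)$ and use the last line of \eqref{eq:weight}. This shows that $|\pv\int_{I_{3r}}f(x-y)\,d\mu(y)|\leq Cw_rr^{1-a}$. So the integral over $I_{3r}$ is at most $Cm/\tau_r$ in absolute value.

For $y\notin I_{3r}$, the number $\cD Z(x,y)$ is the average of $Z'$ between $x$ and $y$. Therefore
\[
\cD Z(x,y)-g\leq Cm+\delta e(y).
\]
If $y\in[x_0+4r,x_0+5r]$, the segment from $x$ to $y$ contains $B$. Then \eqref{eq:deficit} improves this bound to
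\[
\cD Z(x,y)-g\leq Cm-c\delta.
\]
Now $n(y)$ is $\cD Z(x,y)-g$ multiplied by a factor in $[c,C]$. Using \eqref{eq:weight}, \eqref{eq:tail} and \eqref{eq:hyp}, we obtain for small $\epsilon$
\[
N[Z]'(x)\leq C+\frac{Cm+C\epsilon\delta-c\delta}{\tau_r}\leq(C\epsilon-c)\frac{\delta}{\tau_r}.
\]
On the other hand, $|Z_t'|=|\dot m\,\phi_r|\leq C\epsilon\delta/\tau_r$. So $(N[Z]-Z_t)'\leq0$ if $\epsilon$ is small.

\step{Step 3: Conclusion.}
By Step 2 and Lemma~\ref{lem:pools}(ii), the right side of \eqref{eq:barrier} is nonpositive. Since $m(t_*)=0$, we have $\psi(t_*)=0$. Hence $\psi=0$ on $[t_*,t_0]$, that is, $G\leq Z'$. This gives the first inequality of the lemma.

If $A(t_*)\geq b$, take $Z'=b-\delta+m\phi_r$ on $I_{3r}$ and $Y=Z-X$. Again $Y'\leq m\phi_r$, and Step 1 gives $\frac{d}{dt}\frac12\|\psi\|^2\leq\langle Z_t-N[Z],\psi\rangle$. Now $\int_B(G-b+\delta)\,dx\geq c\delta r$, so the bounds for $\cD Z-g$ hold with the opposite signs. Thus $N[Z]'\geq(c-C\epsilon)\delta/\tau_r$, and $Z_t-N[Z]$ is nonincreasing. This gives the second inequality.
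\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bhp}]
Let $t_0\geq t_1+\eta$, and let $\epsilon$ be as in Lemma~\ref{lem:osc}. Fix $\theta\leq1/10$ with $\theta^{a/2}\leq1/2$. Put $\delta_0=(\Lambda-\Lambda^{-1})/2$, and choose $r_0\leq1/10$ with $r_0^{a/2}\leq\min\{\eta,\epsilon\delta_0\}$. For a small $\alpha_0<a/2$, set
\[
r_k=\theta^kr_0,\qquad\delta_k=\the^{\,}\!\!\theta^{k\alpha_0}\delta_0,\qquad Q_k=I_{5r_k}\times[t_0-\epsilon\tau_{r_k},t_0].
\]
Note that $\tau_{r_k}\leq\epsilon\delta_k$. We construct nested intervals $J_k$ of length $2\delta_k$ such that $G\in J_k$ on $Q_k$. We start with $J_0=[\Lambda^{-1},\Lambda]$, which contains all the values of $G$.

Suppose that $J_0,\dots,J_k$ have been found, and let $b$ be the midpoint of $J_k$. For $y\notin I_{5r_k}$, let $j$ be the largest index with $y\in I_{5r_j}$, or $j=0$ if there is none. During the time interval of $Q_k$ we have $G(y,t)\in J_j$, and so $|G(y,t)-b|\leq\delta_k+2(\delta_j-\delta_k)$. Thus the first line of \eqref{eq:hyp} holds with $r=r_k$, $\delta=\delta_k$ and
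\[
e(y)=2\Big(\frac{|y-x_0|}{5\theta r_k}\Big)^{\alpha_0}-2\quad\text{for }y\notin I_{5r_k}.
\]
By \eqref{eq:weight}, the last quantity in \eqref{eq:hyp} is at most
\[
C\int_5^\infty\big((z/5\theta)^{\alpha_0}-1\big)z^{-1-a/2}\,dz.
\]
Choose $\alpha_0$ so small that this is at most $\epsilon$ and $\theta^{\alpha_0}\geq1-\epsilon^2/4$. Lemma~\ref{lem:osc} then provides $J_{k+1}$.

We have shown that the oscillation of $G$ on $Q_k$ is at most $C(r_k/r_0)^{\alpha_0}$. Since $\tau_r\geq cr^2$ and $(x_0,t_0)$ is arbitrary, the theorem follows with $\alpha=\alpha_0/2$.
\end{proof}

\section{Higher Regularity}\label{sec:higher}

The boundary Harnack principle is enough to start a bootstrap.

\begin{theorem}\label{thm:smooth}
If $X$ is a bi-Lipschitz solution on $[t_1,t_2]$, then $X\in C^\infty(I\times(t_1,t_2))$, and $X_t=N[X]$ at every point of this set.
\end{theorem}

We first prove smoothness in time. Let $\delta_h\phi(t)=\phi(t+h)-\phi(t)$. All estimates in this section are local in $(t_1,t_2)$ and hold for small $h>0$. Compact time intervals may be enlarged slightly from one line to the next.

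\begin{proposition}\label{prop:time}
Under the assumptions of Theorem~\ref{thm:smooth}, for every $\sigma>0$ there is $K$ such that $\|\delta_h^KG(\cdot,t)\|_{L^\infty(I)}\leq Ch^\sigma$, locally uniformly in $t$.
\end{proposition}

\begin{proof}
Put $q=\cD X$ and $F(z)=z^{-a}$. Let $d\pi=\frac12|x-y|^{1-a}d\mu(x)\,d\mu(y)$, a finite measure on $I^2$. Then \eqref{eq:weak} reads
\begin{equation}\label{eq:weakq}
\langle X_t,\phi\rangle=\int F(q)\,\cD\phi\,d\pi.
\end{equation}
As an average of $G$, the function $q$ takes values in $[\Lambda^{-1},\Lambda]$. By Theorem~\ref{thm:bhp} it is $C^\alpha$ in $(x,y,t)$, and it equals $G$ on the diagonal.

Write $\|\cdot\|_2$ for the norm of $L^2(d\pi\,dt)$ over a compact time interval. Consider the statement
\begin{equation}\label{eq:P}\tag{$P_\sigma$}
\text{there is $K$ such that $\|\delta_h^Kq\|_2\leq Ch^\sigma$ on every compact time interval.}
\end{equation}
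It holds for $\sigma=\alpha$, and $K$ may always be increased. We show that $(P_\sigma)$ implies $(P_{\sigma'})$ with $\sigma'=\sigma+\alpha/2$.

\step{Step 1: Linearization.}
Fix $\rho\in C_c^\infty(1,2)$ with integral one, and set
\[
q_\epsilon=q-(-1)^K\int\delta_{\epsilon z}^Kq\,\rho(z)\,dz.
\]
The unshifted term $q(t)$ cancels, so $q_\epsilon$ is a linear combination of mollifications of $q$ in time. It is uniformly $C^\alpha$, and
\[
\|q-q_\epsilon\|_2\leq C\epsilon^\sigma,\qquad|q-q_\epsilon|\leq C\epsilon^\alpha,\qquad|\partial_t^lq_\epsilon|\leq C_l\epsilon^{-l}.
\]
Take $\epsilon=h^{\sigma'/(\sigma+\alpha)}$. Then $\epsilon^{\sigma+\alpha}=h^{\sigma'}$, and $h/\epsilon$ is a positive power of $h$. Fix $L\geq K+1$ such that $(h/\epsilon)^{L-1}\leq h^{\sigma'}$. We claim that for $l=L-1$ and $l=L$,
\begin{equation}\label{eq:para}
\delta_h^lF(q)=F'(q_\epsilon)\,\delta_h^lq+R_l,\qquad\|R_l\|_2\leq Ch^{\sigma'}.
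\end{equation}

To see this, apply $\delta_h^l$ to
\[
F(q)=F(q_\epsilon)+F'(q_\epsilon)(q-q_\epsilon)+O(|q-q_\epsilon|^2).
\]
The first term gives $O((h/\epsilon)^l)$, and the last has norm $O(\epsilon^{\sigma+\alpha})$. In the middle term, we replace the time shifts of $F'(q_\epsilon)$ by its value at $t$. The error has norm $O(h^\alpha\epsilon^\sigma)$. What remains is $F'(q_\epsilon)(\delta_h^lq-\delta_h^lq_\epsilon)$, and $\delta_h^lq_\epsilon=O((h/\epsilon)^l)$. This proves \eqref{eq:para}.

\step{Step 2: Energy estimate.}
Let $Y=\delta_h^LX$, so that $\cD Y=\delta_h^Lq$. By \eqref{eq:weakq},
\[
\|Y(t)\|^2=\int_t^{t+h}\int\big(\delta_h^{L-1}F(q)\big)(t')\,\cD Y(t)\,d\pi\,dt'.
\]
By $(P_\sigma)$ and \eqref{eq:para}, both factors have norm $O(h^\sigma)$. Hence $\int\|Y\|^2dt\leq Ch^{1+2\sigma}\leq Ch^{2\sigma'}$.

Next, $Y$ solves
\[
\langle Y_t,\phi\rangle=\int\big(F'(q_\epsilon)\,\cD Y+R_L\big)\cD\phi\,d\pi,
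\]
and $F'(q_\epsilon)\leq-c$. Test with $\chi(t)^2Y$, where $\chi$ is a compactly supported cutoff in time. This gives
\[
\|\chi\,\cD Y\|_2^2\leq C\|R_L\|_2^2+C\int|\chi\dot\chi|\,\|Y\|^2\,dt\leq Ch^{2\sigma'},
\]
which is $(P_{\sigma'})$.

\step{Step 3: Uniform estimate.}
We now know $(P_\sigma)$ for every $\sigma$. The functions $\delta_h^Kq$ are bounded in $C^\alpha$. The $d\pi\,dt$ measure of a small ball centred in $I^2\times\R$ is bounded below by a fixed power of its radius. Hence $\sup|\delta_h^Kq|\leq C\|\delta_h^Kq\|_2^{\nu}$, with $\nu=\nu(a,\alpha)>0$ independent of $\sigma$. Restricting to the diagonal proves the proposition.
\end{proof}

For regularity in space we use the following linear result of Grubb \cite{Gr}; see also \cite[Theorem~1.4]{AR}. Let $J=(r_-,r_+)$ and $d(\xi)=(r_+-\xi)(\xi-r_-)$. Let $\beta>0$ be such that $\beta$, $\beta+a/2$ and $\beta+a$ are not integers. If $u\in C(\R)$ vanishes outside $J$ and $(-\Delta)^{a/2}u=g$ in $J$, then
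\begin{equation}\label{eq:grubb}
\|u/d^{a/2}\|_{C^{\beta+a/2}(\overline J)}\leq C\|g\|_{C^\beta(\overline J)}.
\end{equation}
By scaling, the constant is uniform when $|J|$ ranges over a compact subset of $(0,\infty)$.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Suppose that $G(\cdot,t)$ is bounded in $C^\beta(I)$, locally uniformly in $t$. This is true for $\beta=\alpha$. Interpolating with Proposition~\ref{prop:time}, we see that the bound in that proposition also holds in $C^{\beta'}(I)$ for every $\beta'<\beta$. By the characterization of H\"older spaces through finite differences, $t\mapsto G(\cdot,t)$ is $C^\infty$ with values in $C^{\beta'}(I)$.

The mean of $X$ is constant, by \eqref{eq:weak} with $\phi=1$. So $t\mapsto X(\cdot,t)$ is $C^\infty$ with values in $C^{1+\beta'}(I)$. In particular \eqref{eq:subgrad} holds for every $t\in(t_1,t_2)$. We show that $\beta$ can be increased by $a/4$.

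\step{Step 1: The equation for $u$.}
Fix $t$ and let $J=(r_-,r_+)$. By \eqref{eq:G}, $u$ is continuous on $\R$ and positive in $J$. Define $\tilde v$ on $\overline J$ by $\tilde v\circ X=X_t$.

For $\zeta\in C_c^\infty(J)$ and small $|\epsilon|$, let $V_\epsilon$ be the increasing map that pushes $\mu$ forward to $u+\epsilon\zeta_\xi$. If $U(\xi)=\int_{-\infty}^\xi u$, then $U(V_\epsilon)+\epsilon\zeta(V_\epsilon)=U(X)$. Hence, uniformly on $I$,
\[
V_\epsilon=X-\epsilon\,\zeta(X)/u(X)+o(\epsilon).
\]
The energy is quadratic in the density. With $W_0(z)=W(|z|)$, this gives
\[
E(V_\epsilon)=E(X)+\epsilon\int(W_0*u)\,\zeta_\xi\,d\xi+O(\epsilon^2).
\]
Insert $V_\epsilon$ in \eqref{eq:subgrad} and let $\epsilon\to0$ from both sides. We get $\int(W_0*u)\zeta_\xi=\int\tilde v\zeta$. That is, $f*u=\tilde v$ in $J$ in the sense of distributions. By \eqref{eq:fourier},
\[
c_a(-\Delta)^{a/2}u=\tilde v_\xi=(G_t/G)\circ X^{-1}\quad\text{in }J.
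\]

\step{Step 2: The gain.}
The right side belongs to $C^{\beta'}(\overline J)$. Choose $\beta'>\max\{0,\beta-a/4\}$ admissible in \eqref{eq:grubb}, and put $\gamma=\beta'+a/2$. Then $u/d^{a/2}\in C^\gamma(\overline J)$. This function is bounded below by a positive constant, because $X$ is bi-Lipschitz.

Away from $r_+$, write $u=(\xi-r_-)^{a/2}h_0$, with $h_0$ positive and $C^\gamma$. Then $U=(\xi-r_-)^{1+a/2}h_1$, where
\[
h_1(\xi)=\int_0^1z^{a/2}\,h_0\big(r_-+z(\xi-r_-)\big)\,dz
\]
is also positive and $C^\gamma$. The function $S=U^{2/(2+a)}$ has the derivative
\[
S_\xi=\tfrac{2}{2+a}\,h_0\,h_1^{-a/(2+a)}.
\]
So $S$ is a $C^{1+\gamma}$ diffeomorphism up to $r_-$. The same construction applied to $w$ gives a function $S_0$ that is smooth up to $-1$, and $X=S^{-1}\circ S_0$. Arguing in the same way at the other endpoint, we obtain $G(\cdot,t)\in C^\gamma(I)$, locally uniformly in $t$.

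Since $\gamma>\beta+a/4$, iteration shows that $X$ is smooth. The identity $X_t=N[X]$ now follows from \eqref{eq:weak} and Lemma~\ref{lem:velocity}.
\end{proof}

\section{Regularity of the Free Boundary}\label{sec:fb}

\subsection{Nondegenerate data}
We call $u_0$ \emph{nondegenerate} if the map $X_0$ is Lipschitz. For a density supported on an interval, this says that $u_0\circ X_0\geq cw$.

For example, let $u_0$ be comparable to $\varrho^\beta$ on an interval, where $\varrho$ is the distance to the endpoints and $\beta>-1$. Then $X_0'$ is comparable to $(\varrho\circ X_0)^{(a-2\beta)/(2+a)}$. So $u_0$ is nondegenerate exactly when $\beta\leq a/2=1-s$.

\begin{theorem}[Smoothness of the interfaces]\label{thm:nondeg}
Let $0<s<1$, and let $u$ be the solution of \eqref{eq:euler} with nondegenerate initial datum. Then \eqref{eq:main} holds for all $t>0$. The equation holds classically in $\{r_-<\xi<r_+\}$, and the interfaces move according to Darcy's law,
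\[
\dot r_\pm(t)=\pm\int\frac{u(\xi,t)}{|r_\pm(t)-\xi|^{2-2s}}\,d\xi.
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:comparison}(ii), $X(t)\in\cX$ for every $t>0$. By Theorem~\ref{thm:smooth}, $X$ is smooth on $I\times(0,\infty)$. Hence $r_\pm=X(\pm1,\cdot)$ are smooth. At $\xi=X(x,t)$ we have
\[
r_+-\xi=(1-x)\,\cD X(x,1),\qquad\xi-r_-=(1+x)\,\cD X(x,-1).
\]
So \eqref{eq:G} gives \eqref{eq:main} with
\[
h(X(x,t),t)=\frac{\kappa}{G(x,t)\,\big[\cD X(x,1)\,\cD X(x,-1)\big]^{a/2}},
\]
which is positive and smooth. The remaining claims follow from $X_t=N[X]=(f*u)\circ X$.
\end{proof}

\subsection{General data}
A general $X_0$ may have jumps, which correspond to gaps in the support of $u_0$. We show that it becomes Lipschitz in finite time. The tool is a maximum principle for increments.

\begin{lemma}\label{lem:twopoint}
Let $X,Z$ be bi-Lipschitz solutions, $Y=X-Z$, and
\[
M(t)=\max_{x_1\leq x_2}\big[Y(x_2,t)-Y(x_1,t)\big].
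\]
Put $X^z=Z+zY$ and $k(x,y)=a\int_0^1|X^z(x)-X^z(y)|^{-1-a}dz$. For a.e.\ $t$ with $M(t)>0$, and for every maximizing pair $(x_1,x_2)$,
\[
\dot M\leq-M\int\min\{k(x_1,y),k(x_2,y)\}\,d\mu(y).
\]
In particular, $M$ is nonincreasing.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:smooth}, $M$ is locally Lipschitz, and $\dot M=Y_t(x_2)-Y_t(x_1)$ wherever $M$ is differentiable. Write $k_i=k(x_i,y)$. The identities $X_t=N[X]$ and $Z_t=N[Z]$ give
\[
\dot M=\pv\int\Big[\big(Y(y)-Y(x_2)\big)k_2-\big(Y(y)-Y(x_1)\big)k_1\Big]\,d\mu(y).
\]
By maximality, $Y(y)\leq Y(x_2)$ for $y\geq x_1$, and $Y(y)\geq Y(x_1)$ for $y\leq x_2$. Since each $X^z$ is increasing, $k_2\geq k_1$ for $y>x_2$, and $k_1\geq k_2$ for $y<x_1$. So in each of the three ranges of $y$, replacing both kernels by $\min\{k_1,k_2\}$ can only increase the integrand. The result is $-M\min\{k_1,k_2\}$.
\end{proof}

\begin{proposition}[Eventual nondegeneracy]\label{prop:eventual}
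There is $\ell_0=\ell_0(a)>0$ such that, if $\osc X_0\leq\ell_0$, then $X(\cdot,1)$ is Lipschitz and $X'(\cdot,1)\leq\lambda(2)$.
\end{proposition}

\begin{proof}
By approximation in $H$ we may assume $X_0\in\cX$. The constants below depend only on $a$. For $j\geq0$ put
\[
\theta_j=1-2^{-j},\qquad t_j=1-2^{-ja/2},\qquad Z_j=\lambda(t+\theta_j)x.
\]
Let $M_j(t)$ be the function of Lemma~\ref{lem:twopoint} for $X-Z_j$. Then $M_j\leq M_{j-1}$. We prove by induction that
\begin{equation}\label{eq:induction}
M_j(t)\leq4^{-j}\ell_0\quad\text{for }t\in(t_j,1].
\end{equation}
For $j=0$ this holds because $M_0$ is nonincreasing, $M_0(t)\leq\osc X(t)$, and $X(t)\to X_0$ uniformly as $t\to0$.

Assume \eqref{eq:induction} for $j-1$. Let $t\in(t_{j-1},1]$ satisfy $M_j(t)>0$, and let $(x_1,x_2)$ be a maximizing pair. Since $\lambda(t+\theta_j)-\lambda(t+\theta_{j-1})\geq c2^{-j}$,
\[
c2^{-j}(x_2-x_1)\leq M_{j-1}(t)\leq4^{1-j}\ell_0.
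\]
Thus both $x_2-x_1$ and $M_{j-1}(t)$ are at most $r=C\ell_02^{-j}$. We take $\ell_0$ so small that $r\leq1$.

For $|y-x_1|\leq r$ and $i=1,2$,
\[
|X(x_i)-X(y)|\leq2r\lambda(2)+M_{j-1}\leq Cr,
\]
and the same bound holds for $Z_j$. Hence $k(x_i,y)\geq cr^{-1-a}$. The set of these $y$ has $\mu$-measure at least $cr^{1+a/2}$, wherever $x_1$ lies in $I$. Lemma~\ref{lem:twopoint} therefore gives
\[
\dot M_j\leq-cr^{-a/2}M_j\leq-c\,\ell_0^{-a/2}\,2^{ja/2}M_j\quad\text{a.e. on }(t_{j-1},1].
\]
Since $t_j-t_{j-1}=(2^{a/2}-1)2^{-ja/2}$, the function $M_j$ decreases between $t_{j-1}$ and $t_j$ by at least the factor $\exp(-c\ell_0^{-a/2})$. This is at most $1/4$ if $\ell_0$ is small, which proves \eqref{eq:induction}.

Letting $j\to\infty$, we conclude that $X(x,1)-\lambda(2)x$ is nonincreasing.
\end{proof}

\begin{theorem}[Eventual smoothness]\label{thm:eventual}
Let $0<s<1$. Let $u_0$ be a nonnegative measure of mass $\mu(I)$, supported in an interval of length $\ell>0$, with centre of mass $\xi_c$. Put $T=(\ell/\ell_0)^{3-2s}$. Then the conclusions of Theorem~\ref{thm:nondeg} hold for all $t>T$. Moreover, for $t>T$ and $|x|<1$,
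\[
\frac{w(x)}{\lambda(t+T)}\leq u(X(x,t),t)\leq\frac{w(x)}{\lambda(t)},\qquad\lambda(t)\leq\pm\big(r_\pm(t)-\xi_c\big)\leq\lambda(t+T).
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:eventual} to $\rho^{-1}X(x,\rho^{1+a}t)$ with $\rho=\ell/\ell_0$. This gives $X'(\cdot,T)\leq\rho\lambda(2)=\lambda(2T)$. So $u(T)$ is nondegenerate, and Theorem~\ref{thm:nondeg} applies from time $T$.

By Proposition~\ref{prop:comparison}(ii), $\lambda(t)\leq G\leq\lambda(t+T)$ for $t\geq T$. In view of \eqref{eq:G}, this is the estimate for $u$. The $\mu$-mean of $X$ remains equal to $\xi_c$, and $\mu$ is even. Averaging the bounds $\lambda(t)(1-x)\leq r_+-X(x,t)\leq\lambda(t+T)(1-x)$ gives the estimate for $r_+$. The estimate for $r_-$ follows by reflection.
\end{proof}

Undoing the normalizations of mass and time gives statement (B) of the introduction.

\begin{remark}
Theorem~\ref{thm:eventual} also shows that $u$ approaches the Barenblatt solution with uniform relative error $O(1/t)$, when the two are compared at points of equal mass. The rate cannot be improved, as a Barenblatt solution shifted in time shows. Likewise, the Barenblatt profile shows that the exponent $1-s$ in \eqref{eq:main} is the best possible H\"older exponent for $u$.
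\end{remark}

\end{document}
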